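\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Symp}{\mathrm{Symp}_c}
\newcommand{\MS}{\mathrm{SS}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\numberwithin{equation}{section}

\begin{document}

\title[Action and Growth in Cotangent Bundles]{Asymptotic Action and Linear Growth for Symplectomorphisms of Cotangent Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}


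\begin{abstract}
We prove that every nontrivial compactly supported symplectomorphism of a cotangent bundle, isotopic to the identity or not, has a periodic point of nonzero action. Its period is bounded in terms of the base. It follows that the differentials of the iterates grow at least linearly, which answers a question of Frauenfelder and Schlenk, and that the full symplectomorphism group has no distorted elements.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a closed connected manifold of dimension $d\geq 2$, let $\lambda$ be the canonical $1$-form of $T^*B$, and let $\Symp(T^*B)$ be the group of all compactly supported diffeomorphisms of $T^*B$ that preserve $d\lambda$. The \textit{action} of $\phi\in\Symp(T^*B)$ is the unique compactly supported function $a_\phi$ with
\[
da_\phi=\phi^*\lambda-\lambda .
\]
If $u$ is a point of period $\ell$, its \textit{asymptotic action} is
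\[
a^\infty_\phi(u):=\lim_{n\to\infty}\frac{a_{\phi^n}(u)}{n}=\frac{a_{\phi^\ell}(u)}{\ell}.
\]

When $\phi\neq\id$ is Hamiltonian, it has a fixed point of nonzero action. This goes back to Viterbo \cite{Vit} in $\R^{2d}$ and to Schwarz \cite{Sch} on closed aspherical manifolds, and it was proved for cotangent bundles by Frauenfelder and Schlenk \cite{FS1}. These proofs use spectral invariants, which are defined through an isotopy from the identity to $\phi$. However, $\Symp(T^*B)$ need not be connected. For instance, the powers of the Dehn--Seidel twist of $T^*S^d$ lie in distinct components \cite{Sei1}. In those components the fixed point statement is false, because the standard model of the twist fixes no point in the interior of its support.

Our main result says that the statement holds in every component if one allows periodic points.

\begin{thm}\label{main}
For every closed connected manifold $B$ of dimension at least two there is an integer $J$ with the following property. Every $\phi\in\Symp(T^*B)\setminus\{\id\}$ has a periodic point $u$ of period at most $J$ with
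\[
a^\infty_\phi(u)\neq 0 .
\]
If $\pi_1(B)$ has subgroups of arbitrarily large finite index, one can take $J=1$.
\end{thm}

Fix a Riemannian metric on $T^*B$ and consider the \textit{growth sequence} $\Gamma_n(\phi):=\max\|d\phi^n\|$. Polterovich \cite{Pol} showed that periodic points with different actions give lower bounds for this sequence and for word lengths; see also Gal and K\k{e}dra \cite{GK}. Combining his arguments with Theorem \ref{main}, we obtain two corollaries.

\begin{cor}\label{cor:growth}
For every $\phi\in\Symp(T^*B)\setminus\{\id\}$ there are an arc $\gamma$ and a constant $c>0$ such that
\[
\mathrm{length}(\phi^n\circ\gamma)\geq cn\quad\text{and}\quad\Gamma_n(\phi)\geq cn\qquad\text{for all }n\geq1 .
\]
\end{cor}

\begin{cor}\label{cor:dist}
In every finitely generated subgroup of $\Symp(T^*B)$, the word length of the powers of each nontrivial element grows linearly. Consequently, if $G$ is an irreducible non-uniform lattice in a connected semisimple Lie group with finite center, no compact factors and real rank at least two, then every homomorphism $G\to\Symp(T^*B)$ is trivial.
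\end{cor}

In the identity component, linear growth is due to Frauenfelder and Schlenk \cite{FS1,FS2}. They also studied the components of the powers of the twist over compact rank one symmetric spaces \cite{FS2,FS3}. There they proved that the volume of a $d$-dimensional submanifold grows at least linearly, which gives
\[
\liminf_{n\to\infty}\frac{\log\Gamma_n(\phi)}{\log n}\geq\frac1d ,
\]
and they asked whether $1/d$ can be replaced by $1$ \cite[Question 7.4]{FS2}. Corollary \ref{cor:growth} answers this affirmatively, for every base and every component. The bound is sharp, since the twists themselves grow linearly.

Our proof uses microlocal sheaves. Starting from Guillermou's quantization theorem \cite{Gui}, we attach to the graph of $\phi^j$ a sheaf $F_j$ on $B\times B\times\R$. Its slice $K_j$ at infinity has a very simple structure, and this forces one of $K_0,\dots,K_J$ to be built from the others by cones and direct summands. The model for this relation is Seidel's exact triangle for a Dehn twist \cite{Sei2}. If the periodic points have zero action, the relation lifts to the sheaves $F_j$. Then one graph is contained in the union of the others, and $\phi$ has to be the identity.

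\section{Action and sheaf quantization}

\subsection{The action and finite covers.}
Since $d\geq2$, we have $H^1_c(T^*B;\R)\cong H_{2d-1}(T^*B;\R)=0$, so $a_\phi$ exists. Its uniqueness gives the usual cocycle identity
\begin{equation}\label{cocycle}
a_{\phi\circ\psi}=a_\phi\circ\psi+a_\psi .
\end{equation}
Thus $a_{\phi^n}$ is a Birkhoff sum of $a_\phi$, and the formula for $a_\phi^\infty$ at periodic points follows, as for the disk in \cite{Bec}.

Fix a Riemannian metric on $B$, and $\rho>0$ such that $\phi$ is supported in the interior of $D:=\{|p|\leq\rho\}$. Then $\phi(D)=D$.

\begin{lem}\label{cover}
The map $\phi$ has a lift $\phi'\in\Symp(T^*B')$ for every connected finite cover $B'\to B$. This lift is supported in $\{|p|<\rho\}$, and its action is the pullback of $a_\phi$. It moves base points by a distance at most $\kappa$, where $\kappa$ does not depend on $B'$.
\end{lem}

\begin{proof}
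Every loop of $T^*B$ can be pushed off $D$, so $\phi$ acts trivially on $\pi_1$. Let $\tilde B$ be the universal cover. The set $\{|p|\geq\rho\}\subset T^*\tilde B$ is connected, so some lift $\tilde\phi$ is the identity on it. Conjugating $\tilde\phi$ by a deck transformation gives another lift with this property, hence $\tilde\phi$ itself. Therefore $\tilde\phi$ descends to every cover, and its displacement is bounded. The claim on the action follows from uniqueness.
\end{proof}

\subsection{Microsupports.}
Throughout, $\kk=\mathbb{F}_2$, and a \textit{sheaf} is an object of the bounded derived category of sheaves of $\kk$-vector spaces. We write $\cH^q(F)$ for the cohomology sheaves of $F$, and $K^{\leq q}$, $K^{\geq q}$ for truncations. The \textit{thick subcategory} generated by a family of sheaves consists of the direct summands of the objects obtained from the family by finitely many shifts and cones.

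We denote by $\MS(F)$ the microsupport of $F$, and by $(z,t;\zeta,\tau)$ the points of $T^*(M\times\R)$. We use the following facts from \cite{KS}.

\begin{enumerate}[(S1)]
\item $\MS(F)$ is closed and conic. It lies in the zero section if and only if the sheaves $\cH^q(F)$ are locally constant. If $F$ lies in the thick subcategory generated by $F_1,\dots,F_s$, then $\MS(F)\subset\bigcup_i\MS(F_i)$.

\item The microsupport of a proper direct image, or of a non-characteristic inverse image, lies in the direct, respectively inverse, image of the microsupport \cite[5.4.4, 5.4.13]{KS}. In local coordinates, every point of $\MS(\mathrm{R}\mathcal{H}om(F,F'))$ is of the form $(z;\lim(\zeta_n'-\zeta_n))$, where $(z_n;\zeta_n)\in\MS(F)$, $(z_n';\zeta_n')\in\MS(F')$ and $z_n,z_n'\to z$ \cite[6.4.5]{KS}.

\item If $F$ is a sheaf on $M\times\R$ with $\MS(F)\subset\{\tau\geq0\}$, then the restriction
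\[
\RG(V\times(-\infty,b);F)\to\RG(V\times(a,b);F)
\]
is an isomorphism for $V\subset M$ open and $a<b\leq\infty$ \cite[5.2.3]{KS}.

\item Let $0$ be a regular value of a function $h$, and suppose that the nonzero covectors in $\MS(F)$ are the positive multiples of $dh$ along $\{h=0\}$. Then the sheaves $\cH^q(F)$ are locally constant on $\{h\geq0\}$ and on $\{h<0\}$. In this case, $F$ is \textit{simple} in the sense of \cite[\S7.5]{KS} if and only if $\RG_{\{h\geq0\}}(F)_z$ has total dimension one at the points of $\{h=0\}$.

\item Let $\pi:M'\times M\to M$ be the projection, with $M'$ compact, and let $F$ be simple along a conic Lagrangian $\Lambda$. Suppose that a nonzero covector $v\in T^*M$ comes from exactly one point of $\MS(F)\cap(0_{M'}\times T^*M)$. Suppose also that near this point $\MS(F)$ equals $\Lambda$ and is transverse to $0_{M'}\times T^*M$. Then $\mathrm{R}\pi_*F$ is simple at $v$ \cite[7.5.12]{KS}.
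\end{enumerate}

If $L\subset T^*M$ is an exact Lagrangian and $g$ is a primitive of the canonical form on $L$, we set
\[
\Lambda(L,g):=\{(z,g(z,\xi);-\tau\xi,\tau)\mid(z,\xi)\in L,\ \tau>0\}\subset T^*(M\times\R).
\]
For the graph of $df$, with $g=f$, this is the positive conormal of $\{t=f(z)\}$. The next theorem is proved in \cite[Parts 12 and 13]{Gui}; see also \cite{Vit2}.

\begin{thm*}[Guillermou]
Let $M$ be a closed connected manifold, and let $L\subset T^*M$ be a closed connected exact Lagrangian with primitive $g$. There is a simple sheaf $F$ on $M\times\R$ that vanishes for $t\ll0$ and whose microsupport, outside the zero section, is $\Lambda(L,g)$. It is unique up to isomorphism and shift. For $t\gg0$, its restriction to $M\times\{t\}$ is a shift of $\kk_M$.
\end{thm*}

\section{The sheaves of the iterates}\label{sec:sheaves}

Graphs of Hamiltonian isotopies are quantized in \cite{GKS}, and Lagrangians with conical ends in \cite{JT}. Here we obtain what we need directly from the theorem on closed Lagrangians.

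\subsection{Construction.}
Fix $r>0$ with $3r$ smaller than the injectivity radius of $B$. Let $\delta$ be the distance function on $X:=B\times B$, and set
\[
N:=\{\delta\leq r\},\qquad U:=X\setminus N,\qquad X_0:=\{\delta<2r\}.
\]
The sets $N$, $U$ and $\partial N$ are connected, because $d\geq2$. Fix $J\geq1$, write $a_j:=a_{\phi^j}$, and let $A:=\max_{0\leq j\leq J}\|a_j\|_\infty$. Choose $R$ so large that
\begin{equation}\label{largeR}
A+\frac{\rho^2}{2R}<t_1:=\frac{Rr^2}{4},
\end{equation}
and put $t_0:=2t_1$.

Let $\chi$ be a smooth nondecreasing function with $\chi(s)=s^2/2$ on $[0,2r]$ and $\chi$ constant on $[3r,\infty)$. Then $f:=R\,\chi\circ\delta$ is smooth on $X$, and $N=\{f\leq t_0\}$. Write
\[
df(z)=(w_1(z),w_2(z))\in T^*B\times T^*B=T^*X .
\]
On $X_0$ we have $|w_1|=|w_2|=R\delta$, and each of $w_1,w_2$ is a diffeomorphism from $X_0$ onto $\{|p|<2Rr\}$. For $0\leq j\leq J$, the set
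\[
L_j:=\{(\phi^j(w_1(z)),w_2(z))\mid z\in X\}
\]
is the image of the graph of $df$ under $\phi^j\times\id$. It is a closed exact Lagrangian with primitive $g_j:=f+a_j\circ w_1$. Let $\tilde F_j$ be the sheaf of $(L_j,g_j)$ given by Guillermou's theorem.

Set $X_{\mathrm{in}}:=\{\delta\leq\rho/R\}$, a subset of the interior of $N$. By \eqref{largeR}:
\begin{itemize}
\item on $X_{\mathrm{in}}$ we have $-A\leq g_j<t_1$ and $f<t_1$;
\item on $X_0\setminus X_{\mathrm{in}}$ we have $|w_1|>\rho$, so $\phi^j\circ w_1=w_1$ and $g_j=f$;
\item outside $X_0$ we have $g_j\geq2Rr^2-A>2t_0$.
\end{itemize}
In particular, over $t_1\leq t\leq2t_0$ the set $\Lambda(L_j,g_j)$ is the positive conormal of $\{t=f\}$, for every $j$. At these points both $w_1$ and $w_2$ are nonzero.

Choose $t_2>t_0$ and a smooth function $\theta:\R\to\R$ such that $\theta(t)=t$ for $t\leq t_1$, $0<\theta'\leq1$ on $(-\infty,t_2)$, and $\theta=t_0$ on $[t_2,\infty)$.

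\begin{defn}
We set $F_j:=(\id_X\times\theta)^{-1}\tilde F_j$ and $K_j:=\tilde F_j|_{X\times\{t_0\}}$.
\end{defn}

Thus $F_j$ vanishes for $t<-A$, and for $t\geq t_2$ it is the pullback of $K_j$. The map $\id_X\times\theta$ is non-characteristic for $\tilde F_j$, and it is a diffeomorphism from $X\times(-\infty,t_2)$ onto $X\times(-\infty,t_0)$. Hence $\MS(F_j)\subset\{\tau\geq0\}$. Nonzero covectors of $\MS(F_j)$ with $\tau=0$ occur only over $\partial N\times[t_2,\infty)$, and their component along the first factor $B$ is nonzero. The rest of $\MS(F_j)$ is described by
\[
\Sigma_j:=\{(z,\xi,t)\in T^*X\times\R\mid(z,t;-\xi,1)\in\MS(F_j)\}=\Sigma_j^{\mathrm{in}}\cup\Sigma^{\mathrm{out}},
\]
where
\begin{align*}
\Sigma_j^{\mathrm{in}}&=\{(\phi^j(w_1(z)),w_2(z),g_j(z))\mid z\in X_{\mathrm{in}}\},\\
\Sigma^{\mathrm{out}}&=\{(df(z)/\theta'(t),t)\mid z\in\mathrm{int}(N)\setminus X_{\mathrm{in}},\ \theta(t)=f(z)\}.
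\end{align*}
The first component in $T^*B$ lies in $D$ on $\Sigma_j^{\mathrm{in}}$, and outside $D$ on $\Sigma^{\mathrm{out}}$. Note also that $t\to t_2$ along every sequence in $\Sigma_j$ with $|\xi|\to\infty$.

\subsection{The slice at infinity.}

\begin{defn}
A sheaf $K$ on $X$ is \textit{admissible} if:
\begin{enumerate}[(i)]
\item the sheaves $\cH^q(K)$ are locally constant of finite rank on $N$ and on $U$;
\item $\RG_N(K)_z\cong\kk$, placed in degree $0$, for every $z\in\partial N$;
\item $\RG(X;K)\cong\RG(B;\kk)[-m]$ for some integer $m=m(K)$.
\end{enumerate}
\end{defn}

\begin{lem}\label{admissible}
A shift of $K_j$ is admissible.
\end{lem}

\begin{proof}
Apply (S4) to $\tilde F_j$ and $h=t-f$, and restrict to $t=t_0$. This gives the local constancy in (i). Since $\partial N$ is connected, it also gives (ii) after a shift.

Over a small ball of regular values of $L_j\to X$, the Lagrangian is a finite union of disjoint graphs of differentials. The difference of two of the corresponding primitives has no critical point. Hence, for a dense set of $z\in X$, the line $\{z\}\times\R$ crosses finitely many smooth sheets of the front of $\Lambda(L_j,g_j)$, one at a time. The stalk of $\tilde F_j$ is zero at the bottom of this line, and by (S4) its total dimension changes by one at each crossing. So the ranks in (i) are finite.

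For (iii), let $\pi:B\times B\times\R\to B\times\R$ forget the first factor. The nonzero covectors of $\MS(F_j)$ whose first component vanishes come from the points of $\Sigma^{\mathrm{in}}_j$ with parameter in
\[
Y_j:=\{z\in X_{\mathrm{in}}\mid\phi^j(w_1(z))\in0_B\}.
\]
The map $\phi^j\circ w_1$ is a diffeomorphism on $X_0$. Therefore $Y_j$ is diffeomorphic to $B$, and the transversality condition of (S5) holds. The map $w_2$ embeds $Y_j$ as a closed exact Lagrangian of $T^*B$, with primitive $g_j$.

By (S2) and (S5), the sheaf $\mathrm{R}\pi_*F_j$ is the one that Guillermou's theorem attaches to this Lagrangian. Its restriction to $B\times\{t\}$ is thus a shift of $\kk_B$ for large $t$. By proper base change, the cohomology of this restriction is $\RG(X;K_j)$.
\end{proof}

From now on we shift $F_j$ so that $K_j$ is admissible.

\subsection{Periodic points of zero action.}
Consider the condition
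\begin{equation}\label{zero}
a_{\phi^n}(u)=0\quad\text{whenever }1\leq n\leq J\text{ and }\phi^n(u)=u .
\end{equation}
The next proof uses the method of translation in $t$ introduced by Tamarkin \cite{Tam}; see also \cite{GS}.

\begin{prop}\label{faithful}
If \eqref{zero} holds, then restriction to $t>t_2$ induces isomorphisms
\[
\RHom(F_i,F_j)\to\RHom(K_i,K_j),\qquad0\leq i,j\leq J .
\]
\end{prop}

\begin{proof}
We first claim that
\begin{equation}\label{nochord}
(v,t)\in\Sigma_i\ \text{ and }\ (v,t')\in\Sigma_j\quad\Longrightarrow\quad t=t' .
\end{equation}
If the first component of $v$ lies outside $D$, both points are in $\Sigma^{\mathrm{out}}$. This set is a graph over a subset of $X$, so $t=t'$. Otherwise the two points have parameters in $X_{\mathrm{in}}$, and these parameters agree because $w_2$ is injective there. Call the common parameter $z$ and put $u=w_1(z)$. Then $\phi^i(u)=\phi^j(u)$ and $t-t'=a_i(u)-a_j(u)$. If $i>j$, say, \eqref{cocycle} gives $t-t'=a_{i-j}(\phi^j(u))$, which vanishes by \eqref{zero}. This proves the claim.

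Consider the maps $\alpha(z,t,c)=(z,t)$ and $\beta(z,t,c)=(z,t-c)$. For an interval $S\subset[0,\infty)$, let
\[
E(S):=\RHom(\alpha^{-1}F_i,\beta^{-1}F_j),\quad\text{computed on }X\times\R\times S .
\]
On the region $t>t_2+c$, the two sheaves are the pullbacks of $K_i$ and $K_j$, and this region is the product of $X$ with a convex set. Restricting to it defines maps $E(S)\to\RHom(K_i,K_j)$, which commute with shrinking $S$. Fix $c_0>t_2+A$. Since $E(\{0\})=\RHom(F_i,F_j)$, it suffices to show that all the arrows in
\[
E(\{0\})\leftarrow E([0,\infty))\to E((0,\infty))\to E((c_0,\infty))\to\RHom(K_i,K_j)
\]
are isomorphisms.

\smallskip
\textit{The first two arrows.} By adjunction, $E(S)=\RHom(F_i,\mathrm{R}\alpha_*\beta^{-1}F_j)$, where $\alpha$ and $\beta$ are restricted to $X\times\R\times S$. Let $S$ be $[0,\infty)$ or $(0,\infty)$. Then $\beta$ maps $V\times(a,b)\times S$ onto $V\times(-\infty,b)$, and its fibers are intervals. So the sections of $\mathrm{R}\alpha_*\beta^{-1}F_j$ over $V\times(a,b)$ are $\RG(V\times(-\infty,b);F_j)$ in both cases. By (S3), these restrict isomorphically to $\RG(V\times(a,b);F_j)$, which are the sections for $S=\{0\}$.

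\smallskip
\textit{The third arrow.} Let $H:=\mathrm{R}\mathcal{H}om(\alpha^{-1}F_i,\beta^{-1}F_j)$ on $X\times\R\times(0,\infty)$. Suppose that $(z,t,c;0,0,\sigma)\in\MS(H)$ with $\sigma\neq0$. By (S2), there are sequences
\[
(z_n,t_n;\zeta_n,\tau_n)\in\MS(F_i),\qquad(z_n',t_n';\zeta_n',\tau_n')\in\MS(F_j),
\]
such that $(z_n,t_n)\to(z,t)$, $(z_n',t_n')\to(z,t-c)$, $\zeta_n'-\zeta_n\to0$, and both $\tau_n$ and $\tau_n'$ tend to $-\sigma$. Necessarily $-\sigma>0$. If $\zeta_n$ has a bounded subsequence, the limit points contradict \eqref{nochord}, as $c>0$. If $|\zeta_n|\to\infty$, then both $t_n$ and $t_n'$ tend to $t_2$, which again contradicts $c>0$. So $\MS(H)$ contains no such covector.

Let $G$ be the direct image of $H$ under the projection to the $c$-axis. Over an interval $0<c<c_1$, pick $t_3>t_2+c_1$. The sheaf $H$ vanishes for $t<-A$, and for $t>t_2+c_1$ it is pulled back from $X$. Hence $G$ does not change if we replace $H$ by $H\otimes\kk_{\{t\leq t_3\}}$.

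The projection is proper on the support of this new sheaf. Near $t=t_3$ the new sheaf does not depend on $c$, so its microsupport still contains no covector $(0,0,\sigma)$ with $\sigma\neq0$. By (S2) and (S1), $G$ is locally constant on $(0,\infty)$. The third arrow is the restriction $\RG((0,\infty);G)\to\RG((c_0,\infty);G)$, so it is an isomorphism.

\smallskip
\textit{The last arrow.} For $c>c_0$, the support of $\beta^{-1}F_j$ lies in $\{t>t_2\}$, where $\alpha^{-1}F_i$ is the pullback of $K_i$. By adjunction,
\[
E((c_0,\infty))\cong\RHom(K_i,\mathrm{R}p_*F_j),
\]
where $p:X\times\R\to X$ is the projection. By (S3), restriction to $t>t_2$ identifies $\mathrm{R}p_*F_j$ with $K_j$.
\end{proof}

\begin{cor}\label{criterion}
Assume \eqref{zero}. If one of $K_0,\dots,K_J$ lies in the thick subcategory generated by the others, then $\phi=\id$.
\end{cor}

\begin{proof}
By Proposition \ref{faithful} and the five lemma, restriction to a slice $t>t_2$ is fully faithful on the triangulated category generated by $F_0,\dots,F_J$. Suppose that $K_i$ is a direct summand of an object $P$ obtained from the $K_j$, $j\neq i$, by shifts and cones. By fullness, $P$ is the slice of an object $\tilde P$ obtained in the same way from the $F_j$, $j\neq i$. The morphisms $K_i\to P\to K_i$ lift to $F_i\to\tilde P\to F_i$, and by faithfulness their composition is the identity. So (S1) gives
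\[
\Sigma_i\subset\bigcup_{j\neq i}\Sigma_j .
\]

Let $u\in D$ and write $u=w_1(z)$ with $z\in X_{\mathrm{in}}$. The point $(\phi^i(u),w_2(z),g_i(z))$ lies in $\Sigma_j^{\mathrm{in}}$ for some $j\neq i$. As $w_2$ is injective on $X_{\mathrm{in}}$, we get $\phi^i(u)=\phi^j(u)$. Therefore $\phi^{J!}=\id$. A map of finite order is an isometry of some Riemannian metric. Since $\phi$ is the identity on an open subset of the connected manifold $T^*B$, it is the identity.
\end{proof}

\section{A relation between admissible sheaves}

In this section we assume that $\pi_1(B)$ has no nontrivial finite quotient. The same then holds for the fundamental groups of $X$, $N$ and $U$. For $X$ and $N$ this is clear. If $d\geq3$, then $\pi_1(U)=\pi_1(X)$. If $d=2$, then $B=S^2$ and $U$ is homotopy equivalent to $S^2$. Since $\kk$ is finite, local systems of finite rank on these three spaces are constant.

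\subsection{Locally constant sheaves.}
Let $\cL$ be the category of sheaves on $X$ whose cohomology sheaves are locally constant of finite rank. Its objects are the iterated extensions of shifts of $\kk_X$. The following lemma is a standard tensor nilpotence argument; compare \cite{Tho}.

\begin{lem}\label{nilpotent}
Every nonzero $C\in\cL$ generates $\cL$ as a thick subcategory.
\end{lem}

\begin{proof}
The thick subcategory $\mathcal T$ generated by $C$ is stable under tensor product with objects of $\cL$. We show that it contains $\kk_X$. Complete the unit $\kk_X\to C\otimes C^\vee$ to a triangle
\[
I\xrightarrow{\ e\ }\kk_X\to C\otimes C^\vee\to I[1].
\]
The unit is injective on stalks, so $e$ vanishes on stalks. Since $I$ is constant on each ball, $e$ vanishes on each ball. Cover $X$ by balls $V_1,\dots,V_s$. The class $e\in H^0(X;I^\vee)$ lifts to the cohomology with support in $X\setminus V_i$, for every $i$. So $e^{\otimes s}$ lifts to the cohomology with empty support, and $e^{\otimes s}=0$.

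It follows that the cone of $e^{\otimes s}$ is $\kk_X\oplus I^{\otimes s}[1]$. This cone is also an iterated extension of the objects $I^{\otimes i}\otimes C\otimes C^\vee$, $0\leq i<s$, and these lie in $\mathcal T$.
\end{proof}

\subsection{Truncations.}
Let $K$ be admissible, and write $\cH^q=\cH^q(K)$ and $m=m(K)$. The sheaf $\cH^q$ is constant on $N$ and on $U$, say with stalks $V_N^q$ and $V_U^q$. As $\partial N$ is connected, $\cH^q$ is determined by the generization map $V_N^q\to V_U^q$. By (ii), this map is bijective for $q\neq-1,0$, and there is an exact sequence
\[
0\to V_N^{-1}\to V_U^{-1}\to\kk\to V_N^0\to V_U^0\to0 .
\]
So there are integers $r_q\geq0$ and $\varepsilon\in\{0,1\}$ such that
\begin{equation}\label{cohsheaves}
\cH^{-1}\cong\kk_X^{r_{-1}}\oplus\kk_U^{\varepsilon},\qquad\cH^0\cong\kk_X^{r_0}\oplus\kk_N^{1-\varepsilon},\qquad\cH^q\cong\kk_X^{r_q}\quad(q\neq-1,0).
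\end{equation}
Here $\kk_U$ and $\kk_N$ are extended by zero. We define
\[
T(K):=K^{\leq0}\ \text{ if }m\geq0,\qquad T(K):=K^{\geq-1}\ \text{ if }m<0 .
\]

\begin{lem}\label{finite}
If $q\leq-2$ and $\cH^q\neq0$, then $q\geq m$. If $q\geq1$ and $\cH^q\neq0$, then $q\leq m-d$. As $K$ ranges over all admissible sheaves, $T(K)$ takes finitely many values up to isomorphism.
\end{lem}

\begin{proof}
We use the spectral sequence $H^p(X;\cH^q)\Rightarrow H^{p+q}(X;K)$, in which $0\leq p\leq2d$. By (iii), its limit lies in degrees between $m$ and $m+d$. We also use that $H^0(X;\kk)=H^{2d}(X;\kk)=\kk$.

If the lowest nonzero $\cH^q$ has $q\leq-2$, then $H^0(X;\cH^q)\neq0$ survives, so $q\geq m$. If the highest nonzero $\cH^q$ has $q\geq1$, then $H^{2d}(X;\cH^q)\neq0$ survives, so $q+2d\leq m+d$. This proves the first two claims. They imply that $T(K)$ has cohomology sheaves in degrees $-1$ and $0$ only.

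Suppose that $m\geq0$. Then $r_{-1}\leq\dim H^0(X;\cH^{-1})=\dim H^{-1}(X;K)=0$, and
\[
r_0\leq\dim H^0(X;K)+\dim H^2(X;\cH^{-1})\leq1+\dim H^2(X;\kk_U).
\]
Suppose that $m<0$. Then $r_0\leq\dim H^{2d}(X;\cH^0)=\dim H^{2d}(X;K)=0$, and
\[
r_{-1}\leq\dim H^{2d-1}(X;K)+\dim H^{2d-2}(X;\cH^0)\leq\dim H^{2d-2}(N;\kk).
\]
By \eqref{cohsheaves}, there are finitely many possibilities for $\cH^{-1}$ and $\cH^0$. The sheaf $T(K)$ is determined by these two sheaves and a class in $\mathrm{Ext}^2(\cH^0,\cH^{-1})$. This is a finite-dimensional space over the finite field $\kk$, so it is a finite set.
\end{proof}

\begin{lem}\label{compare}
Let $K$ and $K'$ be admissible, with $T(K)\cong T(K')$. Suppose that $m=m(K)$ and $m'=m(K')$ are both nonnegative or both negative. Then there is a morphism from one of the two sheaves to the other whose cone lies in $\cL$.
\end{lem}

\begin{proof}
Write $T$ for the common truncation. By symmetry, we may assume that $|m|\leq|m'|$.

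Suppose first that $0\leq m\leq m'$. There is a triangle $C[-1]\to T\to K\to C$ with $C=K^{\geq1}$. By Lemma \ref{finite}, $C$ is an iterated extension of sheaves $\kk_X[-q]$ with $1\leq q\leq m-d$. For such $q$,
\[
\Hom(\kk_X[-q-1],K')=H^{q+1}(X;K')=0,
\]
because $q+1\leq m-d+1<m'$. Hence $\Hom(C[-1],K')=0$, and $T\to K'$ extends to a morphism $K\to K'$.

Suppose now that $m'\leq m<0$. There is a triangle $C\to K\to T\to C[1]$ with $C=K^{\leq-2}$. Here $C$ is an iterated extension of sheaves $\kk_X[-q]$ with $m\leq q\leq-2$. For such $q$, Poincar\'e--Verdier duality gives
\[
\Hom(K',\kk_X[1-q])\cong H^{2d-1+q}(X;K')^*=0,
\]
because $2d-1+q\geq2d-1+m>m'+d$. Hence $\Hom(K',C[1])=0$, and $K'\to T$ lifts to a morphism $K'\to K$.

In both cases, the morphisms relating $T$ to $K$ and to $K'$ have cones in $\cL$. By the octahedral axiom, so does the morphism that we constructed.
\end{proof}

\begin{prop}\label{relation}
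There is an integer $J$, depending only on $X$ and $N$, such that among any admissible sheaves $K_0,\dots,K_J$, one lies in the thick subcategory generated by the others.
\end{prop}

\begin{proof}
If $J$ is large enough, Lemma \ref{finite} provides four distinct indices $i,j,i',j'$ for which the truncations are isomorphic and the integers $m$ are all nonnegative or all negative. By Lemma \ref{compare}, after relabeling, there are morphisms $K_i\to K_j$ and $K_{i'}\to K_{j'}$ with cones $C,C'\in\cL$.

If $C'=0$, then $K_{i'}\cong K_{j'}$ and we are done. Otherwise, by Lemma \ref{nilpotent}, $C$ lies in the thick subcategory generated by $C'$. Then $K_i$ lies in the thick subcategory generated by $K_j$, $K_{i'}$ and $K_{j'}$.
\end{proof}

\section{Main results}

\begin{proof}[Proof of Theorem \ref{main}]
We have to find $J$ such that \eqref{zero} implies $\phi=\id$. By Lemma \ref{cover}, condition \eqref{zero} passes to the lift $\phi'$ over any connected finite cover $B'$, and $\phi'=\id$ implies $\phi=\id$. We distinguish two cases.

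\smallskip
\textit{Case 1: the subgroups of finite index of $\pi_1(B)$ have bounded index.} Let $B'$ be the cover given by a subgroup of maximal finite index. Then $\pi_1(B')$ has no nontrivial finite quotient. Let $J$ be the integer given by Proposition \ref{relation} for $B'$. It does not depend on $\phi$. If \eqref{zero} holds, then Lemma \ref{admissible}, Proposition \ref{relation} and Corollary \ref{criterion} give $\phi'=\id$.

\smallskip
\textit{Case 2: $\pi_1(B)$ has subgroups of arbitrarily large finite index.} Take $J=1$. The volume of a ball in a cover of $B$ is bounded in terms of its radius, so $B$ has finite covers of arbitrarily large diameter. Choose $B'$ with diameter larger than $\kappa+r$, where $\kappa$ is as in Lemma \ref{cover}. Carry out the construction of Section \ref{sec:sheaves} for $\phi'$, with the same $r$ and $\rho$.

The sets $\Sigma_0^{\mathrm{in}}$ and $\Sigma_1^{\mathrm{in}}$ lie over $\{\delta\leq\kappa+r\}$, and all other nonzero covectors of $\MS(F_0)$ and $\MS(F_1)$ lie over $N$. So $F_0$ and $F_1$ are locally constant over the nonempty open set $\{\delta>\kappa+r\}$. They vanish for $t\ll0$, hence they vanish over this set.

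Since $U$ is connected, $K_0$ and $K_1$ vanish on $U$. By admissibility, each of them is then a local system of rank one on $N$. Over $\mathbb{F}_2$ this means that $K_0\cong\kk_N\cong K_1$. If \eqref{zero} holds, Corollary \ref{criterion} gives $\phi'=\id$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
Let $u$ be a periodic point with $a_\phi^\infty(u)\neq0$. It lies in the interior of $D$. Let $\gamma$ be a smooth arc in $D$ from $\partial D$ to $u$. The function $a_{\phi^n}$ vanishes on $\partial D$, so
\[
a_{\phi^n}(u)=\int_{\phi^n\circ\gamma}\lambda-\int_\gamma\lambda .
\]
The left-hand side equals $n\,a_\phi^\infty(u)+O(1)$. The arcs $\phi^n\circ\gamma$ stay in the compact set $D$, where $\lambda$ is bounded. So their lengths, which are positive, are bounded below by a positive multiple of $n$. Finally, $\mathrm{length}(\phi^n\circ\gamma)\leq\Gamma_n(\phi)\,\mathrm{length}(\gamma)$.
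\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dist}]
By \eqref{cocycle}, the function $\psi\mapsto\|a_\psi\|_\infty$ is subadditive and invariant under inversion. On a finitely generated subgroup, it is therefore at most a constant times the word length. For $\phi\neq\id$, Theorem \ref{main} gives
\[
\|a_{\phi^n}\|_\infty\geq n\,|a_\phi^\infty(u)|-O(1),\qquad a_\phi^\infty(u)\neq0 .
\]
This proves the first claim. It also shows that $\Symp(T^*B)$ is torsion free.

By \cite{LMR}, the lattice $G$ contains an element of infinite order whose powers have sublinear word length. By the first claim, any homomorphism $G\to\Symp(T^*B)$ sends this element to the identity. The kernel is then infinite, so it has finite index by Margulis' normal subgroup theorem \cite{Mar}. The image is finite and torsion free, hence trivial.
\end{proof}

\begin{rem}
A compactly supported symplectomorphism of an open subset of $T^*B$ extends by the identity. So both corollaries hold for every symplectic manifold that embeds as an open subset of such a cotangent bundle. Our argument does not treat general Liouville manifolds.
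\end{rem}

\end{document}
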